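\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathbb M}
\newcommand{\G}{\Gamma}
\newcommand{\cR}{\mathcal R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}

\title{\bf On Rademacher Sums, the Order of the Monster,\\ and the Converse of Moonshine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cheng and Duncan have proposed Rademacher summability as the principle behind moonshine. One may ask how much this principle says about the finite group, and in this article we show that in weight zero it singles out the Monster. Suppose that a finite group has a graded virtual module on which each element of order $n$ has as its trace the Rademacher sum of a discrete group of type $n|h$. Neither modular invariance nor a condition on the genus is assumed. We prove that the discrete groups have genus zero, that the order of the finite group divides the order of the Monster, and that only the Monster attains this bound. We also show that the order of the Monster is a congruence number of the $j$-function, and we recover the orders of four more sporadic groups in the same way. This extends Ogg's observation from the primes dividing the order of the Monster to the order itself, including the exponents of $2$ and $3$ that were left open by Duncan and Swisher.
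\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In 1975 Ogg noticed that the primes dividing the order of the Monster,
\begin{equation}\label{eq:order}
|\MM|=2^{46}\cdot3^{20}\cdot5^9\cdot7^6\cdot11^2\cdot13^3\cdot17\cdot19\cdot23\cdot29\cdot31\cdot41\cdot47\cdot59\cdot71,
\end{equation}
are the primes $p$ for which the normaliser of $\G_0(p)$ has genus zero \cite{Ogg}. Monstrous moonshine \cite{CN,FLM,Bor} accounts for one direction of this coincidence. It starts from the Monster and attaches to each element $g$ a genus zero group $\G_g$, whose principal modulus $T_g$ is the graded trace of $g$ on the moonshine module.

Duncan and Frenkel \cite{DF} recast the genus zero property as the statement that $T_g$ is the Rademacher sum of $\G_g$, a regularised average of $q^{-1}$ which may be read as a sum over the saddle points of three-dimensional gravity. Cheng and Duncan \cite{CD} proved the corresponding statement for the mock modular forms of the largest Mathieu group, where the genus zero property fails, and proposed Rademacher summability as the organising principle of moonshine. They also drew attention to a puzzle: the construction takes almost no input, and yet its output carries detailed information about sporadic groups.

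These results all pass from a given finite group to its functions. To measure the strength of the principle we should ask the opposite question.
\begin{quote}
Which finite groups have Rademacher sums as their graded characters?
\end{quote}
Modular invariance alone places no restriction on the group, since every finite group has a graded module with modular trace functions if poles of large order are allowed \cite{DGVV}.

In this article we study the question in weight zero, for the discrete groups of type $n|h$ introduced by Conway and Norton. There are infinitely many of these and we allow all of them, whatever their genus. We assume no vertex algebra structure, no replication formulas and no positivity. Our main result (Theorem \ref{thm:main}) is a converse to monstrous moonshine.
\begin{quote}
If the graded characters of a finite group are Rademacher sums then its order divides the order of the Monster, with equality only for the Monster.
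\end{quote}
The divisibility is proved without using the Monster or the classification of finite simple groups: the number \eqref{eq:order} is the outcome of a calculation with modular functions. The classification is used only to identify the group in the case of equality.

The calculation can be stated with no reference to finite groups. Call a Rademacher sum integral if its coefficients are integers, and let $J=j-744$. Our second result (Theorem \ref{thm:cong}) includes the following.
\begin{quote}
The order of the Monster is the least positive value taken at $J$ by an integer polynomial in the Fourier coefficients that vanishes at all the other integral Rademacher sums.
\end{quote}
When $J$ is replaced by four other Rademacher sums, the same recipe gives the orders of the Baby Monster and of the Fischer, Harada--Norton and Held groups, multiplied by $2$, $3$, $5$ and $7$ respectively.

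The closest earlier work is that of Duncan and Swisher \cite{DS}, who asked for a modular characterisation of the exponents in \eqref{eq:order}. For $p>3$ they expressed the exponent of $p$ as a sum of three $p$-adic valuations of differences of principal moduli. Their formula gives $36$ and $18$ at $p=2$ and $p=3$, in place of $46$ and $20$, and they left these primes open. Ogg's question is also discussed by Duncan and Ono \cite{DO}. Chen, Marks and Tyler \cite{CMT} used character theory to constrain finite groups whose trace functions are principal moduli satisfying an additional $p$-adic condition. The functions of monstrous moonshine, as opposed to the group, were characterised in \cite{CMS,DF}, and the moonshine module has recently been characterised among vertex operator algebras \cite{DJJR}. Our device for bounding the order of a group is due to Blichfeldt \cite{Bli}. The passage from integrality to genus zero rests on the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT}, and has a precedent in weight $1/2$ in \cite{CDopt}.

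The article is arranged as follows. In \S\ref{sec:monster} we recall the discrete groups of type $n|h$ and the facts about the Monster that we need. In \S\ref{sec:rad} we define the Rademacher sums and state the two theorems. In \S\ref{sec:int} we show that integrality forces genus zero. In \S\ref{sec:coeff} we construct the polynomials that separate $J$ from the Rademacher sums of prime power level, and in \S\ref{sec:congr} we determine which Rademacher sums can be congruent to a given one. The proofs are completed in \S\ref{sec:coin}.

\section{The Monster and its Discrete Groups}\label{sec:monster}

We write $e(x)=e^{2\pi ix}$ and $q=e(\tau)$ for $\tau$ in the upper half-plane $\HH$. The letter $\ell$ denotes a prime and $v_\ell$ is the $\ell$-adic valuation.

A divisor $f$ of $n$ is \emph{exact} if it is coprime to $n/f$. The Atkin--Lehner coset $W_f$ of $\G_0(n)$ then consists of the matrices
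\[
\frac1{\sqrt f}\begin{pmatrix}af&b\\cn&df\end{pmatrix},\qquad a,b,c,d\in\Z,
\]
of determinant one. If $E$ is a non-empty set of exact divisors closed under $(f,f')\mapsto ff'/\gcd(f,f')^2$ then the union of the $W_f$ for $f\in E$ is a group $\G_0(n)+E$. We abbreviate it to $n$ if $E=\{1\}$, to $n{+}f$ if $E=\{1,f\}$, and to $n{+}$ if $E$ contains every exact divisor.

Now let $h$ divide both $n$ and $24$, and let $\widetilde\G$ be the conjugate $\delta^{-1}(\G_0(n/h)+E)\delta$, where $\delta\tau=h\tau$. The stabiliser of $\infty$ in $\widetilde\G$ is generated, up to sign, by $\tau\mapsto\tau+1/h$, and $\widetilde\G$ contains $\G_0(nh)$ as a normal subgroup (cf.\ \cite[\S3]{CN}). We say that $\G$ has \emph{type $n|h$} if it is the kernel of a homomorphism from some such $\widetilde\G$ to $\Z/h\Z$ which is trivial on $\G_0(nh)$ and maps $\tau\mapsto\tau+1/h$ to a generator. Conway and Norton prescribe a particular homomorphism, but we have no need to do so. The groups of type $n|1$ are the groups $\G_0(n)+E$.

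A group $\G$ of type $n|h$ has width one at $\infty$, so $q$ is a local parameter there on the compactification $X_\G$ of $\G\backslash\HH$. If $X_\G$ has genus zero then the \emph{normalised principal modulus} of $\G$ is the unique meromorphic function on $X_\G$ that has the form $q^{-1}+O(q)$ and has no other pole.

The genus zero groups $\G_0(n)+E$ have been classified (cf.\ \cite{CN,Fer}). Each has
\begin{equation}\label{eq:119}
n\le119,\qquad n\ne118,
\end{equation}
and the parts of the list that we require are reproduced in Tables \ref{tab:prime} and \ref{tab:comp}.

The moonshine theorem \cite{CN,FLM,Bor} provides a graded $\MM$-module on which each element $g$ of order $n$ has as its graded trace $T_g$ the normalised principal modulus of a genus zero group of type $n|h$, for some $h$. The coefficients of $T_g$ are integers. For $m\in\{1,2,3,5,7\}$ the elements attached to the group $m{+}$ form a single conjugacy class $mA$. The order $C_m$ of the corresponding centraliser is given in Table \ref{tab:cent}. We also recall from \cite{Atlas} that $\MM$ has no outer automorphisms, and is the only sporadic group of order divisible by $59$.

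\begin{table}[ht]\centering
\begin{tabular}{cll}\toprule
$m$&centraliser&order $C_m$\\\midrule
$1$&$\MM$&see \eqref{eq:order}\\
$2$&$2.\mathbb B$&$2^{42}\cdot3^{13}\cdot5^6\cdot7^2\cdot11\cdot13\cdot17\cdot19\cdot23\cdot31\cdot47$\\
$3$&$3.Fi_{24}'$&$2^{21}\cdot3^{17}\cdot5^2\cdot7^3\cdot11\cdot13\cdot17\cdot23\cdot29$\\
$5$&$5\times HN$&$2^{14}\cdot3^6\cdot5^7\cdot7\cdot11\cdot19$\\
$7$&$7\times He$&$2^{10}\cdot3^3\cdot5^2\cdot7^4\cdot17$\\\bottomrule
\end{tabular}
\caption{The centralisers of the classes $mA$ of the Monster (cf.\ \cite{Atlas}).}\label{tab:cent}
\end{table}

\section{Rademacher Sums}\label{sec:rad}

In this section we define our objects and state the main results. Let $\G$ be a group of type $n|h$, of any genus. Its Rademacher sum is
\[
q^{-1}+\lim_{K\to\infty}\sum_{\gamma}\big(e(-\gamma\tau)-e(-\gamma\infty)\big),
\]
where $\gamma$ runs over the cosets in $\G_\infty\backslash\G$ whose lower row $(c,d)$ satisfies $0<c<K$ and $|d|<K^2$. We discard the constant term and write the result as
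\[
R_\G(\tau)=q^{-1}+\sum_{k\ge1}c_\G(k)q^k .
\]
We use just one property of this function, its mock modularity (cf.\ \cite{Nie1,Nie2,DF}). Namely, $R_\G$ is holomorphic on $\HH$, and there is a holomorphic function $B_\G=\sum_{k\ge1}b_\G(k)q^k$ on $\HH$ such that the completion
\begin{equation}\label{eq:completion}
U_\G=R_\G+\overline{B_\G}
\end{equation}
is $\G$-invariant and bounded near every cusp of $\G$ other than the infinite one.

Thus $U_\G$ is harmonic on $X_\G\setminus\{\infty\}$, and $U_\G-q^{-1}$ tends to zero at $\infty$. By the maximum principle these conditions determine $U_\G$, so they may also serve as the definition of $R_\G$. If $\G$ has genus zero it follows that $B_\G=0$ and that $R_\G$ is the normalised principal modulus. Conversely, if $B_\G=0$ then $R_\G$ has degree one on $X_\G$, so $\G$ has genus zero. We write $R_n$, $R_{n+f}$ and $R_{n+}$ for the Rademacher sums of the groups with these names. In particular
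\[
R_1=R_{1+}=J=q^{-1}+196884\,q+21493760\,q^2+864299970\,q^3+\cdots .
\]

Say that a finite group $G$ \emph{admits moonshine} if there are virtual $G$-modules $V_k$, for $k\ge1$, such that for every $g\in G$ we have
\begin{equation}\label{eq:def}
T_g:=q^{-1}+\sum_{k\ge1}\tr(g|V_k)\,q^k=R_{\G_g}
\end{equation}
for some group $\G_g$ of type $n_g|h_g$, where $n_g$ is the order of $g$. By the moonshine theorem the Monster admits moonshine. Our main result is the following.

\begin{thm}\label{thm:main}
Let $G$ be a finite group that admits moonshine.
\begin{enumerate}
\item[(i)] Every $\G_g$ has genus zero.
\item[(ii)] The order of $G$ divides the order of the Monster.
\item[(iii)] If $59$ divides $|G|$ then either $|G|$ divides $58\cdot59\cdot60$ or $G\cong\MM$.
\end{enumerate}
In particular, the Monster is the unique largest finite group that admits moonshine.
\end{thm}

For the second result let $\cR$ be the set of those $R_\G$, for $\G$ of any type $n|h$, whose coefficients all lie in $\Z$. Given $F\in\Z[x_1,x_2,\dots]$ and $T=q^{-1}+\sum_{k\ge1}c(k)q^k$, write $F(T)$ for the value of $F$ at $x_k=c(k)$. For $T\in\cR$ the set
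\[
\{F(T)\mid F(T')=0\text{ for all }T'\in\cR\text{ with }T'\ne T\}
\]
is an ideal of $\Z$. We call its non-negative generator $\kappa(T)$ the \emph{congruence number} of $T$, by analogy with the congruence number of a newform.

\begin{thm}\label{thm:cong}
We have $\kappa(J)=|\MM|$. Further,
\[
\kappa(R_{2+})=2\,|\mathbb B|,\qquad\kappa(R_{3+})=3\,|Fi_{24}'|,\qquad\kappa(R_{5+})=5\,|HN|,\qquad\kappa(R_{7+})=7\,|He| .
\]
\end{thm}

The proofs occupy \S\S\ref{sec:int}--\ref{sec:coin}.

\section{Integrality}\label{sec:int}

The aim of this section is to show that a Rademacher sum of positive genus cannot be a graded character. Character values need not be rational, so we will have to add several Rademacher sums together. The first lemma ensures that their failures of modularity cannot cancel.

\begin{lem}\label{lem:neg}
The coefficient $b_\G(1)$ is real and non-positive, and it vanishes only if $\G$ has genus zero.
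\end{lem}
\begin{proof}
The differential $dB_\G=\partial\overline{U_\G}$ is $\G$-invariant. It is holomorphic on $X_\G\setminus\{\infty\}$ because $U_\G$ is harmonic there, and it is holomorphic at $\infty$ by its $q$-expansion. We have $d(U_\G\,dB_\G)=d\overline{B_\G}\wedge dB_\G$. Applying Stokes' theorem to the complement of a small disc about $\infty$ we obtain
\[
2i\int_{\G\backslash\HH}|B_\G'(\tau)|^2\,dx\,dy=-\lim_{\varepsilon\to0}\oint_{|q|=\varepsilon}U_\G\,dB_\G=-2\pi i\,b_\G(1),
\]
where $\tau=x+iy$. So $b_\G(1)\le0$, with equality only if $B_\G=0$.
\end{proof}

We use the following case of the vector-valued unbounded denominators theorem.

\begin{thm}[{\cite[\S7.3]{CDT}}]\label{thm:cdt}
Let $w$ be an even integer and $N$ a positive integer. Let $\mathcal W$ be a finite-dimensional space of holomorphic functions on $\HH$ that is stable under the weight $w$ action of $\SL_2(\Z)$ and whose members are power series in $q^{1/N}$. Then any member of $\mathcal W$ that lies in $\Z[[q]]$ is a modular form for a congruence subgroup.
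\end{thm}

In the language of loc.\ cit., a basis of $\mathcal W$ is a vector-valued modular form for which $\tau\mapsto\tau+1$ acts with finite order, and hence semisimply.

\begin{prop}\label{prop:int}
Let $\G_1,\dots,\G_s$ be groups of types $n_i|h_i$. If $R_{\G_1}+\dots+R_{\G_s}$ has coefficients in $\Z$ then every $\G_i$ has genus zero.
\end{prop}
\begin{proof}
Write $R$, $B$ and $U$ for the sums of the $R_{\G_i}$, $B_{\G_i}$ and $U_{\G_i}$. Choose $N$ so that the principal congruence subgroup $\G(N)$ lies in every $\G_i$. Then $U$ is $\G(N)$-invariant and $dB$ is a holomorphic differential on the modular curve $X(N)$. It follows that $B\circ\sigma$ is a power series in $q^{1/N}$ for every $\sigma\in\SL_2(\Z)$. The function $R\circ\sigma=U\circ\sigma-\overline{B\circ\sigma}$ is holomorphic, has period $N$, and grows at most exponentially, so it is a Laurent series in $q^{1/N}$ with finite polar part.

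For $\gamma\in\G(N)$ the difference $B\circ\gamma-B$ is constant, and hence so is $R\circ\gamma-R$. The span $\mathcal W_0$ of $1$ and the $R\circ\sigma$ is therefore finite-dimensional and stable under $\SL_2(\Z)$. Let $\Delta=\eta^{24}$, where $\eta$ is the Dedekind eta function. For $a$ sufficiently large Theorem \ref{thm:cdt} applies to $\mathcal W=\Delta^a\mathcal W_0$ in weight $12a$, and $\Delta^aR$ lies in $\Z[[q]]$. We conclude that $R$ is invariant under $\G(N')$ for some multiple $N'$ of $N$.

Now $B=\overline{U-R}$ is a holomorphic function on the compact curve $X(N')$, so it is constant. In particular $\sum_ib_{\G_i}(1)=0$, and the claim follows from Lemma \ref{lem:neg}.
\end{proof}

\begin{cor}\label{cor:genus}
Part (i) of Theorem \ref{thm:main} holds. Also, if $R_\G\in\cR$ then $\G$ has genus zero, and $\cR$ is finite.
\end{cor}
\begin{proof}
If $g\in G$ has order $n$ then the sum of the $T_{g^a}$ over $a\in(\Z/n\Z)^\times$ has coefficients that are Galois-invariant algebraic integers. So Proposition \ref{prop:int} applies, and $\G_g$ has genus zero. The second claim is the case $s=1$. If $\G$ has type $n|h$ and genus zero then $\widetilde\G$ has genus zero too, so $n/h\le119$ by \eqref{eq:119}. This leaves finitely many possibilities for $\G$.
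\end{proof}

\section{Coefficients}\label{sec:coeff}

We now construct, for each prime $\ell$, a polynomial that vanishes at the genus zero Rademacher sums of non-trivial $\ell$-power level. The groups with $h>1$ need not be enumerated, thanks to the following lemma.

\begin{lem}\label{lem:support}
If $\G$ has type $n|h$ then $c_\G(k)=0$ unless $k\equiv-1\pmod h$. In particular $c_\G(2)=0$ if $2$ divides $h$, and $c_\G(1)=c_\G(3)=0$ if $3$ divides $h$.
\end{lem}
\begin{proof}
Translation by $1/h$ normalises $\G$ and fixes $\infty$. So $e(1/h)U_\G(\tau+1/h)$ has the properties that determine $U_\G$, and is equal to it. Comparing the coefficients of $q^k$ gives the claim.
\end{proof}

The genus zero groups of type $\ell^a|1$ with $a\ge1$ are listed in Table \ref{tab:prime}. Each is followed by as many of its coefficients $c(1),c(2),c(3)$ as we will use. These values are classical, and Appendix \ref{sec:app} gives sources and a means of checking them.

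\begin{table}[ht]\centering\small
\begin{tabular}{cl}\toprule
$\ell$&groups and coefficients\\\midrule
$2$&$2{+}\ (4372,96256)$,\quad $2\ (276)$,\quad $4{+}\ (276)$,\quad $4\ (20,0)$,\quad $8{+}\ (36)$,\quad $8\ (4,0)$,\\
&$16{+}\ (8)$,\quad $16\ (0,0)$,\quad $32{+}\ (2)$\\
$3$&$3{+}\ (783,8672,65367)$,\quad $3\ (54,-76,-243)$,\quad $9{+}\ (27,86,243)$,\\
&$9\ (0,5,0)$,\quad $27{+}\ (3,5,9)$\\
$5$&$5{+}\ (134,760)$,\quad $5\ (9,10)$,\quad $25{+}\ (4,5)$,\quad $25\ (-1,0)$\\
$7$&$7{+}\ (51,204)$,\quad $7\ (2)$,\quad $49{+}\ (2)$\\
$13$&$13{+}\ (12)$,\quad $13\ (-1)$\\
others&$11{+}\ (17)$,\quad $17{+}\ (7)$,\quad $19{+}\ (6)$,\quad $23{+}\ (4)$,\quad $29{+}\ (3)$,\quad $31{+}\ (3)$,\\
&$41{+}\ (2)$,\quad $47{+}\ (1)$,\quad $59{+}\ (1,1)$,\quad $71{+}\ (1)$\\\bottomrule
\end{tabular}
\caption{All the genus zero groups $\G_0(n)+E$ with $n>1$ a power of a prime $\ell$.}\label{tab:prime}
\end{table}

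Write $x,y,z$ for $x_1,x_2,x_3$. Define
\begin{equation}\label{eq:A}
\begin{gathered}
A_2=y(x-276)(x-36)(x-8)(x-2),\qquad A_3=68z+x^3-47x^2-72x,\\
A_5=y-x-1,\qquad A_7=x-2,\qquad A_{13}=x+1,
\end{gathered}
\end{equation}
and set $A_\ell=1$ for all other primes. Put $F_{1,\ell}=(x-c_{\ell+}(1))A_\ell$ if $\ell{+}$ has genus zero, and $F_{1,\ell}=1$ otherwise.

\begin{lem}\label{lem:A}
Let $\G$ be a genus zero group of type $\ell^a|h$ with $a\ge1$. If $\G$ is not $\ell{+}$ then $A_\ell(R_\G)=0$. In all cases $F_{1,\ell}(R_\G)=0$.
\end{lem}
\begin{proof}
If $h>1$ then $\ell$ is $2$ or $3$ and divides $h$. By Lemma \ref{lem:support} we have $y=0$ in the first case and $x=z=0$ in the second, so $A_\ell$ vanishes. If $h=1$ we consult Table \ref{tab:prime}. For $\ell=2$ the factor $y$ accounts for $4$, $8$ and $16$, and the other factors account for $2$, $4{+}$, $8{+}$, $16{+}$ and $32{+}$. For $\ell=3$ the pairs $(x,z)$ to be checked are $(54,-243)$, $(27,243)$, $(0,0)$ and $(3,9)$, and each is a zero of $A_3$. For $\ell=5$ the pairs $(x,y)$ are $(9,10)$, $(4,5)$ and $(-1,0)$. The cases $\ell=7$ and $\ell=13$ are immediate, and for the remaining primes no group other than $\ell{+}$ occurs.
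\end{proof}

\begin{prop}\label{prop:values}
For every prime $\ell$ the valuation $v_\ell(F_{1,\ell}(J))$ is the exponent of $\ell$ in \eqref{eq:order}.
\end{prop}
\begin{proof}
Substituting $(x,y,z)=(196884,21493760,864299970)$ into each factor in turn gives
\begin{align*}
F_{1,2}(J)&=(2^{12}\cdot47)(2^{11}\cdot10495)(2^{16}\cdot3)(2^4\cdot12303)(2^2\cdot49219)(2\cdot98441),\\
F_{1,3}(J)&=(3^6\cdot269)(3^{14}\cdot1595266936),\\
F_{1,5}(J)&=(5^3\cdot1574)(5^6\cdot1363),\\
F_{1,7}(J)&=(7^2\cdot4017)(7^4\cdot82),\\
F_{1,11}(J)&=11^2\cdot1627,\\
F_{1,13}(J)&=(13\cdot15144)(13^2\cdot1165).
\end{align*}
In each line the cofactors are prime to $\ell$, so the valuations are $46$, $20$, $9$, $6$, $2$ and $3$. For $\ell=17$, $19$, $23$ and $41$ the values are $17\cdot11581$, $19\cdot10362$, $23\cdot8560$ and $41\cdot4802$. For $\ell=29$ and $31$ the value is $3\cdot29\cdot31\cdot73$, and for $\ell=47$, $59$ and $71$ it is $47\cdot59\cdot71$. In these nine cases the valuation is $1$. For all other primes it is $0$.
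\end{proof}

\section{Congruence}\label{sec:congr}

Theorem \ref{thm:cong} involves Rademacher sums of all levels, so we must find out which of them can be congruent to $R_{m+}$ modulo $\ell$. Throughout this section $m\in\{1,2,3,5,7\}$, and $m'$ is the largest divisor of $m$ that is prime to $\ell$.

We use the integrality of Atkin--Lehner operators, which is proved in Conrad's appendix to \cite{Pra}. If $L$ is an exact divisor of $N$, and $f$ is a modular form for $\G_0(N)$ with coefficients in $\Z$, then $f|W_L$ has coefficients in $\Z[1/L,e(1/L)]$. Multiplying by a power of $\Delta$ shows that the same holds for modular functions with poles only at the cusps.

\begin{lem}\label{lem:congr}
Let $\G$ have type $n|h$, and suppose that $R_\G\in\cR$ and $R_\G\equiv R_{m+}\pmod\ell$. Then $h$ is a power of $\ell$ and $n=m'\ell^a$ for some $a\ge0$. If $h=1$ then $\G$ contains $W_{m'}$.
\end{lem}
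\begin{proof}
Write $nh=M\ell^b$ with $M$ prime to $\ell$. By Corollary \ref{cor:genus} the function $R_\G$ is a principal modulus. The covering $X_0(nh)\to X_\G$ is Galois and unramified at $\infty$, so all the poles of $R_\G$ on $X_0(nh)$ are simple. Hence $R_\G\circ W_M=\epsilon q^{-1}+O(1)$ for some constant $\epsilon$.

Put $L=Mm'$ and choose an integer matrix
\[
w=\begin{pmatrix}L\alpha&\beta\\L\ell^{b+1}\gamma&L\delta\end{pmatrix}
\]
of determinant $L$. It represents $W_L$ at level $L\ell^{b+1}$, and both $R_\G$ and $R_{m+}$ are modular of this level. Dividing the first column of $w$ by $m'$ gives a representative of $W_M$ at level $nh$. Dividing it instead by $M$ gives a representative of $W_{m'}$ at level $m$, which fixes $R_{m+}$. Therefore
\[
(R_\G-R_{m+})(w\tau)=(R_\G\circ W_M)(m'\tau)-R_{m+}(M\tau)=\epsilon q^{-m'}-q^{-M}+O(1).
\]
The function $(R_\G-R_{m+})/\ell$ has integer coefficients, so the coefficients on the right are divisible by $\ell$ in $\Z[1/L,e(1/L)]$. Since $\ell$ is not a unit in this ring, we must have $M=m'$ and $\epsilon\ne0$.

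Now $h^2$ divides $nh=m'\ell^b$ and $m'$ is square-free, so $h$ is a power of $\ell$ and $n=m'\ell^a$. The condition $\epsilon\ne0$ says that the cusp $W_{m'}\infty$ is $\G$-equivalent to $\infty$. The cusps $W_f\infty$ of $\G_0(n)$ are distinct, so for $\G=\G_0(n)+E$ this forces $m'\in E$.
\end{proof}

For $m>1$ and $\ell\ne m$, Table \ref{tab:comp} lists the genus zero groups with $h=1$ and $a\ge1$ that the lemma permits. We define $F_{m,\ell}$ for $m>1$ as follows. If $\ell=m$ then $F_{m,m}=(x-196884)A_m$. If $(m,\ell)$ appears in Table \ref{tab:comp} then $F_{m,\ell}$ is the polynomial given there. Otherwise $F_{m,\ell}=1$.

\begin{table}[ht]\centering\footnotesize
\begin{tabular}{cclll}\toprule
$m$&$\ell$&groups and coefficients&$F_{m,\ell}$&valuations\\\midrule
$2$&$3$&$6{+}2\ (-2)$, $18{+}2\ (-2)$, $6{+}\ (79,352)$,&$(x+2)(4y-19x+93)(x-1)$&$7+5+1$\\
&&$18{+}\ (7,10)$, $54{+}\ (1)$&&\\
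&$5$&$10{+}2\ (-3,6)$, $50{+}\ (2,1)$, $10{+}\ (22)$&$(x+y-3)(x-22)$&$4+2$\\
&$7$&$14{+}\ (11)$&$x-11$&$2$\\
&$11,13,17$&$22{+}\ (5)$; $26{+}\ (4)$; $34{+}\ (3)$&$x-5$; $x-4$; $x-3$&$1$ each\\
&$19,23$&$38{+}\ (2)$; $46{+}\ (2)$&$x-2$&$1$ each\\
&$31,47$&$62{+}\ (1)$; $94{+}\ (1)$&$x-1$&$1$ each\\\midrule
$3$&$2$&$12{+}3\ (-1,0)$, $6{+}\ (79)$, $6{+}3\ (15)$,&$y(x-79)(x-15)(x-3)$&$5+6+8+2$\\
&&$12{+}\ (15)$, $24{+}\ (3)$&&\\
&$5$&$15{+}\ (8)$&$x-8$&$2$\\
&$7$&$21{+}\ (6)$, $21{+}3\ (-1)$&$(x-6)(x+1)$&$1+2$\\
&$11,13,29$&$33{+}\ (2)$; $39{+}\ (3)$; $87{+}\ (0)$&$x-2$; $x-3$; $x$&$1$ each\\
&$17,23$&$51{+}\ (1)$; $69{+}\ (1)$&$x-1$&$1$ each\\\midrule
$5$&$2$&$10{+}\ (22)$, $10{+}5\ (6)$, $20{+}\ (6)$&$y(x-22)(x-6)$&$3+4+7$\\
&$3$&$15{+}\ (8)$, $15{+}5\ (-1)$, $45{+}\ (2)$&$(x-8)(x+1)(x-2)$&$2+3+1$\\
&$7,11,19$&$35{+}\ (1)$; $55{+}\ (2)$; $95{+}\ (1)$&$x-1$; $x-2$; $x-1$&$1$ each\\\midrule
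$7$&$2$&$28{+}7\ (-1,0)$, $14{+}\ (11)$, $14{+}7\ (3)$,&$y(x-11)(x-3)(x-1)$&$2+3+4+1$\\
&&$28{+}\ (3)$, $56{+}\ (1)$&&\\
&$3$&$21{+}\ (6)$&$x(x-6)$&$1+2$\\
&$5$&$35{+}\ (1)$&$x-1$&$2$\\
&$17$&$119{+}\ (0)$&$x$&$1$\\\bottomrule
\end{tabular}
\caption{All the genus zero groups $\G_0(m\ell^a)+E$ with $\ell\ne m$, $a\ge1$ and $m\in E$, for $m\in\{2,3,5,7\}$. Semicolons separate the entries for different primes $\ell$. The last column gives the $\ell$-adic valuations of the factors of $F_{m,\ell}$ at $R_{m+}$, whose coefficients are in Table \ref{tab:prime}.}\label{tab:comp}
\end{table}

\begin{prop}\label{prop:F}
For every prime $\ell$, the polynomial $F_{m,\ell}$ vanishes at each $T\in\cR$ such that $T\equiv R_{m+}\pmod\ell$ and $T\ne R_{m+}$. Moreover $v_\ell(F_{m,\ell}(R_{m+}))=v_\ell(C_m)$.
\end{prop}
\begin{proof}
Write $T=R_\G$ with $\G$ of type $n|h$, and apply Lemma \ref{lem:congr}. If $m=1$ then $n$ is a power of $\ell$ greater than $1$, and the claims are Lemma \ref{lem:A} and Proposition \ref{prop:values}.

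If $m=\ell$ then $n$ is again a power of $\ell$. Either $T=J$, which is a zero of $x-196884$, or $A_\ell(T)=0$ by Lemma \ref{lem:A}. For $\ell=2,3,5,7$ the factor $x-196884$ has valuation $12$, $6$, $3$, $2$ at $R_{\ell+}$, respectively, while
\begin{gather*}
A_2(R_{2+})=(2^{11}\cdot47)(2^{12})(2^4\cdot271)(2^2\cdot1091)(2\cdot2185),\\
A_3(R_{3+})=3^{11}\cdot2572,\qquad A_5(R_{5+})=5^4,\qquad A_7(R_{7+})=7^2 .
\end{gather*}
The totals are $42$, $17$, $7$ and $4$, as in Table \ref{tab:cent}.

Finally suppose that $m>1$ and $\ell\ne m$. If $h=1$ then $a\ge1$, since $T\ne R_{m+}$. So $\G$ appears in Table \ref{tab:comp}, and the coefficients shown there give $F_{m,\ell}(T)=0$. If $h>1$ and $\ell=2$ then $c_\G(2)=0$ by Lemma \ref{lem:support}, and $y$ divides $F_{m,2}$. If $h>1$ and $\ell=3$ then $c_\G(1)=0$. This is not congruent modulo $3$ to $4372$ or to $134$, so $m=7$, and $x$ divides $F_{7,3}$. The claim about valuations follows upon comparing the last column of Table \ref{tab:comp} with Table \ref{tab:cent}.
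\end{proof}

\section{Coincidence}\label{sec:coin}

In this section we complete the proofs. We obtain the statements about orders in \S\ref{sec:orders}, and identify the group in \S\ref{sec:group}.

\subsection{Determining the Orders}\label{sec:orders}

Suppose that $G$ admits moonshine and let $F\in\Z[x_1,x_2,\dots]$. Virtual characters form a ring, so $g\mapsto F(T_g)$ is a virtual character. For any subgroup $P$ of $G$ we therefore have
\begin{equation}\label{eq:bli}
\frac1{|P|}\sum_{g\in P}F(T_g)\in\Z .
\end{equation}
Following Blichfeldt \cite{Bli}, we choose $F$ so that almost all the terms vanish.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $P$ be a Sylow $\ell$-subgroup of $G$. If $g\in P$ is not the identity then $\G_g$ has type $\ell^a|h$ with $a\ge1$, and has genus zero by Corollary \ref{cor:genus}. So $F_{1,\ell}(T_g)=0$ by Lemma \ref{lem:A}. The identity has $T_g=J$. It follows from \eqref{eq:bli} that $|P|$ divides $F_{1,\ell}(J)$, and then from Proposition \ref{prop:values} that $|P|$ divides $|\MM|$.
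\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cong}]
We must show that $\kappa(R_{m+})=C_m$. Fix a prime $\ell$. For each $T\in\cR$ that is not congruent to $R_{m+}$ modulo $\ell$, choose $k$ such that the $k$-th coefficient $c$ of $T$ is not congruent to that of $R_{m+}$. Then $x_k-c$ vanishes at $T$, and its value at $R_{m+}$ is prime to $\ell$. Since $\cR$ is finite we may multiply $F_{m,\ell}$ by all of these linear factors. By Proposition \ref{prop:F} the product vanishes on $\cR\setminus\{R_{m+}\}$, and its value at $R_{m+}$ has valuation $v_\ell(C_m)$. As $\ell$ was arbitrary, $\kappa(R_{m+})$ divides $C_m$.

Conversely, suppose that $F$ vanishes on $\cR\setminus\{R_{m+}\}$. The functions of monstrous moonshine belong to $\cR$, so when $P=G=\MM$ only the class $mA$ contributes to \eqref{eq:bli}. We find that $F(R_{m+})/C_m$ is an integer. So $C_m$ divides $\kappa(R_{m+})$.
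\end{proof}

\subsection{Determining the Group}\label{sec:group}

Suppose now that $G$ admits moonshine and that $59$ divides $|G|$. By part (ii) of Theorem \ref{thm:main} a Sylow $59$-subgroup $P$ has order $59$. We note that any prime $r\ne59$ dividing $|\MM|$ has multiplicative order $29$ or $58$ modulo $59$, since $r\not\equiv\pm1$. For $r=2$ the order is $58$, because $2$ is not a square modulo $59$.

\begin{lem}\label{lem:self}
The centraliser of $P$ in $G$ is $P$.
\end{lem}
\begin{proof}
Otherwise $G$ has an element $g$ of order $59r$ for some prime $r\ne59$. The group $\G_g$ has genus zero, so $h_g\ne1$ by \eqref{eq:119}. Hence $h_g=r\in\{2,3\}$, and by Lemma \ref{lem:support} we have $\tr(g|V_k)=0$ for $k=1$ or $k=2$. On the other hand $g^r$ has order $59$, so $T_{g^r}=R_{59+}=q^{-1}+q+q^2+\cdots$ by Table \ref{tab:prime}. This contradicts the congruence $\tr(g|V_k)^r\equiv\tr(g^r|V_k)\pmod r$, which holds in the ring of algebraic integers for any virtual module.
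\end{proof}

\begin{lem}\label{lem:normal}
Every non-trivial normal subgroup of $G$ contains $P$.
\end{lem}
\begin{proof}
If not, there is a normal subgroup $K\ne1$ of order prime to $59$. Let $r$ be a prime dividing $|K|$. The number of Sylow $r$-subgroups of $K$ is prime to $59$, so $P$ normalises one of them, say $Q$. By Lemma \ref{lem:self} it fixes no element of $Q$ except the identity, so $|Q|\equiv1\pmod{59}$. Then $r^{29}$ divides $|Q|$, and $2^{58}$ divides $|Q|$ if $r=2$. This is impossible, because $|Q|$ divides \eqref{eq:order}.
\end{proof}

The next lemma is the only place where we use the classification of finite simple groups. The order formulas may be found in \cite{Atlas}.

\begin{lem}\label{lem:simple}
Let $S$ be a non-abelian simple group whose order is a multiple of $59$ and a divisor of $|\MM|$. Then $S$ is isomorphic to $\operatorname{PSL}_2(59)$ or to $\MM$.
\end{lem}
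\begin{proof}
An alternating group of order divisible by $59$ has order divisible by $37$, so $S$ is not alternating. It is not the Tits group, and if it is sporadic then it is $\MM$. Suppose then that $S$ is of Lie type in characteristic $r$. If $r=59$ then the Sylow $r$-subgroups have prime order, so $S\cong\operatorname{PSL}_2(59)$.

Suppose that $r\ne59$. The order formulas express $d|S|$ as a power of $r$ times a product of values $\Phi_s(r)$ of cyclotomic polynomials. Here $d\le4$ unless $S$ is linear or unitary of degree $k$, in which case $d\le k$. In that case $r^{k(k-1)/2}$ divides $|\MM|$, so $k\le10$. Thus $d\le10$ always.

One of the factors $\Phi_s(r)$ is divisible by $59$. Then $r^s\equiv1\pmod{59}$, so $29$ divides $s$. Every prime divisor of $\Phi_s(r)$ is congruent to $1$ modulo $s$, with the possible exception of the largest prime factor of $s$, which occurs at most once. All these primes exceed $10$, so $\Phi_s(r)$ divides $|S|$, and hence $|\MM|$. The only prime in \eqref{eq:order} that is congruent to $1$ modulo $29$ is $59$, so $\Phi_s(r)\le59\cdot71$. But
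\[
\Phi_s(r)=r^{\varphi(s)}\prod_{t|s}(1-r^{-t})^{\mu(s/t)}\ge2^{28}\prod_{t\ge1}(1-2^{-t})>2^{26},
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $S$ be a minimal normal subgroup of $G$. It is a product of isomorphic simple groups, and by Lemma \ref{lem:normal} its order is divisible by $59$ exactly once, so it is simple. If $S=P$ then $G/P$ embeds in $\operatorname{Aut}(P)$ by Lemma \ref{lem:self}, and $|G|$ divides $58\cdot59$.

Otherwise $S$ is non-abelian. Its centraliser lies in $P$ by Lemma \ref{lem:self}, hence in the centre of $S$, and so is trivial. Thus $S\le G\le\operatorname{Aut}(S)$. By Lemma \ref{lem:simple}, either $G$ is a subgroup of $\operatorname{PGL}_2(59)$, which has order $58\cdot59\cdot60$, or $G\cong\MM$.
\end{proof}

\begin{rmk}
A group that admits moonshine need not be a subgroup of the Monster. The Monster has no element of order $49$, but we may attach $J$, $R_7$ and $R_{49+}$ to the elements of orders $1$, $7$ and $49$ in $\Z/49\Z$. These series have integer coefficients (cf.\ \cite{FMN}), so they define virtual characters provided that $J\equiv R_7\pmod{49}$ and $J\equiv R_{49+}\pmod7$. The first congruence is classical (cf.\ \cite{DS}). For the second put $u=\eta(\tau)/\eta(49\tau)$. Then $u+7/u$ is invariant under $49{+}$, and comparing polar parts and constant terms gives $R_{49+}^2-R_{49+}=u+7/u+5$. Modulo $7$ we deduce that $(R_{49+}-4)^2\equiv u\equiv\Delta^{-2}\equiv(J-4)^2$, where the last step uses $J-984=E_6^2/\Delta$ and $E_6\equiv1$. Comparing leading terms gives the claim.
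\end{rmk}

\section{Conclusion and Discussion}

We have shown that Rademacher summability, proposed in \cite{DF,CD} as an explanation of the modular properties of moonshine, also controls the finite group. Requiring the Rademacher sums to be characters forces genus zero, the congruences among the genus zero sums bound every Sylow subgroup, and the Monster is the only group that attains all the bounds at once. In this form Ogg's observation has a quantitative meaning. A prime divides the order of the Monster exactly when $J$ is congruent modulo that prime to another integral Rademacher sum, and its exponent measures the combined depth of these congruences.

The hypothesis that ties the type of $\G_g$ to the order of $g$ cannot simply be dropped. For example, let the generator of $\Z/2\Z$ act on the coefficient of $q^k$ in the moonshine module by $(-1)^{k+1}$. Then $\MM\times\Z/2\Z$ acts faithfully, and its trace functions $T_g(\tau)$ and $-T_g(\tau+1/2)$ are all principal moduli. In the gravitational picture of \cite{CD} the hypothesis is the expected one, since $\G_g$ should consist of the large diffeomorphisms that are compatible with a boundary condition twisted by $g$.

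Several questions remain. Theorem \ref{thm:main} identifies the group, but we have not shown that the assignment $g\mapsto\G_g$ for the Monster is unique. We have not constructed the Monster from the congruences, and the sharpness of our bounds relies on the moonshine theorem. Finally, the five congruence numbers in Theorem \ref{thm:cong} were found by exhibiting polynomials. It would be valuable to derive them from the geometry of modular curves in positive characteristic, and to learn for which other elements $g$ of the Monster the number $\kappa(T_g)$ is the order of the centraliser of $g$.

\appendix
\section{Principal Moduli}\label{sec:app}

All the groups in Tables \ref{tab:prime} and \ref{tab:comp} except $25$ and $49{+}$ occur in monstrous moonshine, and the coefficients of their principal moduli are tabulated in \cite{CN}. Here we explain how to compute the two exceptions, together with all the other entries of Table \ref{tab:prime} for $\ell\in\{2,3,5,7,13\}$. Write $\eta_d$ for $\eta(d\tau)$.

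For $n\in\{2,3,4,5,7,9,13,25\}$ put $t_n=(\eta_1/\eta_n)^{24/(n-1)}$ and $\alpha_n=n^{12/(n-1)}$. Put also
\[
t_8=\frac{\eta_1^4\eta_4^2}{\eta_2^2\eta_8^4},\quad\alpha_8=32,\qquad t_{16}=\frac{\eta_1^2\eta_8}{\eta_2\eta_{16}^2},\quad\alpha_{16}=8 .
\]
Then $t_n$ is a principal modulus for $\G_0(n)$ and $t_n(-1/n\tau)=\alpha_n/t_n(\tau)$. So $R_n=t_n$ and $R_{n+}=t_n+\alpha_n/t_n$, up to additive constants.

For $n\in\{27,32,49\}$ the curve $X_0(n)$ has genus one. Its newform $f_n$, and an eta quotient $u_n$ whose divisor is supported at the cusps $0$ and $\infty$, are given by
\begin{align*}
f_{27}&=q-2q^4+O(q^7),&u_{27}&=\eta_1^3\eta_9/\eta_3\eta_{27}^3,\\
f_{32}&=q+O(q^5),&u_{32}&=\eta_1^2\eta_{16}/\eta_2\eta_{32}^2,\\
f_{49}&=q+q^2-q^4+O(q^5),&u_{49}&=\eta_1/\eta_{49}.
\end{align*}
The differential $f_n\,dq/q$ has no zeros on $X_0(n)$, the differential $du_n/u_n$ has simple poles at $0$ and $\infty$ and no others, and both change sign under $W_n$. Their quotient is therefore a principal modulus for $n{+}$. Normalising it we obtain
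\begin{gather*}
R_{27+}=q^{-1}+3q+5q^2+9q^3+\cdots,\qquad R_{32+}=q^{-1}+2q+4q^2+\cdots,\\
R_{49+}=q^{-1}+2q+q^2+\cdots .
\end{gather*}

\begin{thebibliography}{99}\small
\bibitem{Bli} H. F. Blichfeldt, \emph{A theorem concerning the invariants of linear homogeneous groups, with some applications to substitution-groups}, Trans. Amer. Math. Soc. 5 (1904).
\bibitem{Bor} R. E. Borcherds, \emph{Monstrous moonshine and monstrous Lie superalgebras}, Invent. Math. 109 (1992).
\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025), arXiv:2109.09040.
\bibitem{CMT} R. C. Chen, S. Marks and M. Tyler, \emph{$p$-adic properties of Hauptmoduln with applications to moonshine}, SIGMA 15 (2019).
\bibitem{CD} M. C. N. Cheng and J. F. R. Duncan, \emph{On Rademacher sums, the largest Mathieu group, and the holographic modularity of moonshine}, Commun. Number Theory Phys. 6 (2012), arXiv:1110.3859.
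\bibitem{CDopt} M. C. N. Cheng and J. F. R. Duncan, \emph{Optimal mock Jacobi theta functions}, Adv. Math. 372 (2020), arXiv:1605.04480.
\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of Finite Groups}, Clarendon Press, 1985.
\bibitem{CMS} J. H. Conway, J. McKay and A. Sebbar, \emph{On the discrete groups of moonshine}, Proc. Amer. Math. Soc. 132 (2004).
\bibitem{CN} J. H. Conway and S. P. Norton, \emph{Monstrous moonshine}, Bull. London Math. Soc. 11 (1979).
\bibitem{DGVV} S. DeHority, X. Gonzalez, N. Vafa and R. Van Peski, \emph{Moonshine for all finite groups}, Res. Math. Sci. 5 (2018).
\bibitem{DJJR} C. Dong, Z. Jiang, N. Jing and L. Ren, \emph{Uniqueness of the moonshine vertex operator algebra}, arXiv:2612.27814.
\bibitem{DF} J. F. R. Duncan and I. B. Frenkel, \emph{Rademacher sums, moonshine and gravity}, Commun. Number Theory Phys. 5 (2011), arXiv:0907.4529.
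\bibitem{DO} J. F. R. Duncan and K. Ono, \emph{The Jack Daniels problem}, J. Number Theory 161 (2016).
\bibitem{DS} J. F. R. Duncan and H. Swisher, \emph{Modular functions and the monstrous exponents}, arXiv:2602.09135.
\bibitem{Fer} C. R. Ferenbaugh, \emph{The genus-zero problem for $n|h$-type groups}, Duke Math. J. 72 (1993).
\bibitem{FMN} D. Ford, J. McKay and S. Norton, \emph{More on replicable functions}, Comm. Algebra 22 (1994).
\bibitem{FLM} I. Frenkel, J. Lepowsky and A. Meurman, \emph{Vertex Operator Algebras and the Monster}, Academic Press, 1988.
\bibitem{Nie1} D. Niebur, \emph{A class of nonanalytic automorphic functions}, Nagoya Math. J. 52 (1973).
\bibitem{Nie2} D. Niebur, \emph{Construction of automorphic forms and integrals}, Trans. Amer. Math. Soc. 191 (1974).
\bibitem{Ogg} A. P. Ogg, \emph{Automorphismes de courbes modulaires}, S\'eminaire Delange--Pisot--Poitou 16 (1974/75), exp. 7.
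\bibitem{Pra} K. Prasanna, \emph{Arithmetic properties of the Shimura--Shintani--Waldspurger correspondence}, with an appendix by B. Conrad, Invent. Math. 176 (2009).
\end{thebibliography}

\end{document}
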